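\documentclass[fleqn,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\Res}{Res}
\def\QQ{\mathbb{Q}}
\def\EE{\mathbb{E}}
\def\cT{\mathcal{T}}
\def\cK{\mathcal{K}}
\def\cD{\mathcal{D}}
\def\cR{\mathcal{R}}

\title[Square ice on quadrangulations of arbitrary genus]{Square ice on quadrangulations of arbitrary genus: a continued fraction approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We enumerate the Eulerian orientations of $4$-valent maps of arbitrary genus, that is, the ice configurations on the dual quadrangulations. We also treat the configurations whose height function is well defined modulo an integer $M$. These include proper $3$-colorings and integer height functions. All these ensembles are shown to be governed, in all genera at once, by a single continued fraction. We deduce that the number of rooted configurations of genus $\gamma$ and size $N$ is equivalent to an explicit constant times $(4\sqrt3\,\pi)^N(N\log N)^{2\gamma-2}$. This extends to every genus a planar theorem of Bousquet-M\'elou and Elvey Price. The constants are those predicted by the theory of the $c=1$ string on a circle.
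\end{abstract}

\maketitle

\section{Introduction}
The ice model consists in orienting the edges of a $4$-valent graph so that two edges enter each vertex. It was solved on the square lattice by Lieb \cite{Lieb}. On random planar maps, it was solved with matrix integrals by Kostov \cite{Ko} and Zinn-Justin \cite{ZJ}. After a numerical study by Elvey Price and Guttmann \cite{EPG}, a rigorous planar solution was found by Bousquet-M\'elou and Elvey Price \cite{BEP}. They proved that the number of rooted configurations with $N$ vertices grows like $(4\sqrt3\,\pi)^N(N\log N)^{-2}$. This solution was later refined by weighting the two types of vertices \cite{EPZJ} or the local minima of the height function \cite{BEP2}.

The logarithm is the signature of a central charge $c=1$. In \cite{Ko,ZJ}, the continuum limit was identified with a boson compactified on a circle and coupled to gravity, a theory whose free energy had been computed in all genera by Gross and Klebanov \cite{GK}. This predicts the asymptotic number of ice configurations on every orientable surface. For undecorated maps, the analogous statement is a classical theorem \cite{BC}. For the ice model we know of no proof in any positive genus, although recursions on the genus are available for the related $O(n)$ model \cite{BE}. One difficulty is that the height function, on which \cite{BEP,BEP2} rely, becomes multivalued.

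Our approach is related to the work of Fusy and Guitter \cite{FG} on a different question, that of distances in planar quadrangulations. They showed that two ensembles, one of which weights the local maxima of the distance, are encoded in continued fraction expansions of one and the same series. They extracted the distance statistics through Hankel-type determinants, and identified the coefficients of this series as conserved quantities. For arbitrary height functions and in arbitrary genus, we use a conserved \emph{operator}, whose classical limit coincides with their first conserved quantity. This operator is tridiagonal, so its spectrum is again described by a continued fraction.

We use this operator in two steps. We first obtain an exact formula for the ice model in all genera, with a control on the multivaluedness of the height. We then derive from it the asymptotic number of configurations in each genus, constant included.

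Several ingredients are borrowed. Fermi gas and character expansion formulations of the model go back to \cite{Ko,ZJ} and rest on \cite{IZ}. Diagonalizing an integral operator through a commuting differential operator is a classical device \cite{SP}. Our relation between the two spectra is of the type found in \cite{Mat,DU}.

Sect.~\ref{sec:ens} defines the ensembles and states the results. In Sect.~\ref{sec:transfer}, we express the generating functions through a transfer operator, which Sect.~\ref{sec:conserved} diagonalizes by means of the conserved operator. Sect.~\ref{sec:genus} extracts the contribution of each genus, with a closed formula for the torus, and Sect.~\ref{sec:sing} carries out the singularity analysis. Sect.~\ref{sec:concl} mentions what remains open. Two technical estimates are proved in Appendices A and B.

\section{Ensembles of oriented quadrangulations and their enumeration}
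\label{sec:ens}

\subsection{A family of generating functions}
Maps are connected and drawn on closed oriented surfaces. Loops and multiple edges are allowed, and quadrangulations need not be bipartite. Given an orientation of the edges, the \emph{winding} of a closed path is its number of forward steps minus its number of backward steps. A \emph{configuration} is a quadrangulation whose edges are oriented so that the contour of each face has winding $0$. By duality, configurations with $N$ faces are the Eulerian orientations of $4$-valent maps with $N$ vertices.

For $M\geq1$, we say that a configuration is \emph{$M$-periodic} if all its windings are multiples of $M$. For $M=\infty$, we require that they all vanish. Three cases are of special interest.
\begin{itemize}
\item For $M=1$ there is no constraint, and we get the ice model.
\item For $M=3$ we get the proper $3$-colorings of quadrangulations, up to a cyclic shift of the colors. Indeed, a sum of four terms $\pm1$ vanishes as soon as it vanishes modulo $3$.
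\item For $M=\infty$ we get the \emph{height functions}, i.e.\ the integer labelings of the vertices which vary by $\pm1$ along edges, up to a global shift.
\end{itemize}

Let $F^{(M)}$ be the generating function of $M$-periodic configurations, with a weight $g$ per face, a weight $n$ per vertex, and the usual inverse symmetry factor. In genus $\gamma$, a configuration with $N$ faces has $N+2-2\gamma$ vertices. We may therefore write
\[
F^{(M)}=\sum_{\gamma\geq0}g^{2\gamma-2}F^{(M)}_\gamma(t)\ ,\qquad t=gn\ .
\]
The number of these configurations which are \emph{rooted}, i.e.\ have a marked edge, is
\[
c^{(M)}_\gamma(N)=2N\,[t^{N+2-2\gamma}]F^{(M)}_\gamma(t)\ .
\]

For height functions, we also consider a refined generating function $F^{(\infty)}(n,u,v)$. It has a weight $n$ per local minimum, $v$ per local maximum and $u$ per other vertex. A height function with a single local minimum is the distance to that vertex, so the term linear in $n$ corresponds to the second weighting of \cite{FG}.

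\subsection{An exact formula in all genera}
Set $\beta_j=j(j+A-1)(j+B-1)$. The two-sided continued fraction equation
\begin{equation}
E=\nu+\cfrac{g\beta_{\nu+1}}{E-\nu-1-\cfrac{g\beta_{\nu+2}}{E-\nu-2-\cdots}}
+\cfrac{g\beta_{\nu}}{E-\nu+1-\cfrac{g\beta_{\nu-1}}{E-\nu+2-\cdots}}
\label{eq:cf}
\end{equation}
has a unique solution $E=E(\nu;A,B)$ in $\nu+g\,\QQ[\nu,A,B][[g]]$. It starts as $E=\nu-g(\beta_{\nu+1}-\beta_\nu)+O(g^2)$. We may thus define $\ell=\ell(\nu;A,B)$ in $g\,\QQ[\nu,A,B][[g]]$ by
\begin{equation}
2g^2\,\partial_g\ell=-\partial_AE-g\,(2\nu+B)\ .
\label{eq:ell}
\end{equation}

Our first result is that, \emph{for all positive integers $n$ and $M$,}
\begin{equation}
\exp\big(M\,F^{(M)}\big)=\frac{[z^n]\prod_{k\geq0}\big(1+z\,\lambda_k^M\big)}{\prod_{k=0}^{n-1}(g^k\,k!)^M}\ ,
\qquad \lambda_k=g^k\,k!\;e^{\ell(k;1,1)}\ ,
\label{eq:exact}
\end{equation}
\emph{while height functions are enumerated by}
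\begin{equation}
F^{(\infty)}(n,u,v)=\sum_{k=0}^{n-1}\ell(k;u-n+1,v-n+1)\ .
\label{eq:exactheight}
\end{equation}
At each order in $g$ the generating functions are polynomials in $n$, so these formulas determine them entirely.

\subsection{Asymptotic enumeration}
Define positive rational numbers $b_j$ and $\kappa_\gamma^{(M)}$ by
\begin{equation}
\sum_{j\geq0}b_j\,x^{2j}=\frac{x}{\sin x}\ ,\qquad
\sum_{\gamma\geq0}\kappa^{(M)}_\gamma x^{2\gamma}=\frac{x}{\sin x}\cdot\frac{3x/M}{\sin(3x/M)}\ ,
\label{eq:kappa}
\end{equation}
with $\kappa_\gamma^{(\infty)}=b_\gamma$. Our main result is that, \emph{for every genus $\gamma\geq0$ and every $M\in\{1,2,\ldots,\infty\}$, we have as $N\to\infty$}
\begin{equation}
c^{(M)}_\gamma(N)\sim\frac{3^\gamma\,\kappa^{(M)}_\gamma}{18}\;\big(4\sqrt3\,\pi\big)^{N+2-2\gamma}\;(N\log N)^{2\gamma-2}\ .
\label{eq:main}
\end{equation}

The case $\gamma=0$ is the estimate of \cite{BEP}. The second series in \eqref{eq:kappa} is the one which generates the free energies of \cite{GK}, for a circle whose radius is $M/3$ times the self-dual radius. In particular, $3$-colorings sit exactly at the self-dual point.

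Formula \eqref{eq:main} also compares the ensembles. A uniform rooted ice configuration of genus $\gamma$ is $M$-periodic with a probability tending to $\kappa^{(M)}_\gamma/\kappa^{(1)}_\gamma$. On the torus, this limit is $(1+9/M^2)/10$. The height is single-valued with limiting probability $1/10$ in genus $1$ and $7/664$ in genus $2$.

\section{Reduction to a transfer operator}
\label{sec:transfer}
In this section and the next, all identities are between formal power series in $g$. A \emph{Gaussian matrix} has independent standard complex Gaussian entries. We write $(A)_k=A(A+1)\cdots(A+k-1)$.

\subsection{An operator on symmetric functions}
Take integers $1\leq n\leq u\leq v$, and set $A=u-n+1$ and $B=v-n+1$. Let $W'=GG^\dagger$, where $G$ is an $n\times v$ Gaussian matrix. For a partition $\mu$ with at most $n$ parts, let $s_\mu$ be the Schur function, set $k_i=\mu_i+n-i$, and set
\[
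[c]_\mu=\prod_{(i,j)\in\mu}(c+j-i)=\prod_{i=1}^n\frac{(c-n+1)_{k_i}}{(c-n+1)_{n-i}}\ .
\]
We define a kernel $\cK$ and an operator $\cT$, acting on symmetric functions of the eigenvalues, by
\begin{align*}
\cK(W,W')&=\sum_\mu\frac{g^{|\mu|}\,[u]_\mu}{[n]_\mu[v]_\mu}\,s_\mu(W)\,s_\mu(W')\ ,\\
(\cT f)(W)&=\EE\Big[\cK(W,W')\,e^{\frac g2\Tr W'^2}f(W')\Big]\ .
\end{align*}

The eigenvalues of $W'$ have a density proportional to $\prod_{i<j}(x_i-x_j)^2\prod_ix_i^{B-1}e^{-x_i}$. Writing Schur functions as ratios of determinants and using Andr\'eief's identity, we obtain the Hankel-type determinant
\[
\EE\Big[s_\mu(W')\,s_{\mu'}(W')\,e^{\frac g2\Tr W'^2}\Big]=\frac{\det(m_{k_i+k'_j})_{1\leq i,j\leq n}}{\prod_{k<n}k!\,(B)_k}\ ,
\qquad m_k=\sum_{j\geq0}\frac{g^j\,(B)_{k+2j}}{2^j\,j!}\ .
\]
Here the $m_k$ are the moments of the formal weight $x^{B-1}e^{-x+gx^2/2}/\Gamma(B)$ on $(0,\infty)$. Let us introduce the one-variable operator
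\begin{equation}
T\,x^j=\sum_{k\geq0}\delta_k\,m_{k+j}\,x^k\ ,\qquad \delta_k=\frac{g^k\,(A)_k}{k!\,(B)_k}\ .
\label{eq:T}
\end{equation}
It acts on power series in $g$ whose coefficients are polynomials in $x$. The coefficient of $s_\mu(W)s_\mu(W')$ in $\cK$ equals $\prod_i\delta_{k_i}/\prod_{k<n}\delta_k$. Hence, if we identify $s_\mu$ with $x^{k_1}\wedge\cdots\wedge x^{k_n}$, the operator $\cT$ is an exterior power:
\begin{equation}
\cT=\frac{\wedge^nT}{\prod_{k<n}g^k(A)_k}\ .
\label{eq:wedge}
\end{equation}

The kernel $\cK$ will arise from two classical identities (see \cite{IZ}),
\begin{equation}
e^{g\Tr X}=\sum_\mu\frac{g^{|\mu|}s_\mu(I_n)}{[n]_\mu}\,s_\mu(X)\ ,\qquad
\int s_\mu(UXU^\dagger Y)\,dU=\frac{s_\mu(X)\,s_\mu(Y)}{s_\mu(I)}\ .
\label{eq:IZ}
\end{equation}
Here $dU$ is the Haar measure and $I$ is the identity matrix of the same size as $U$.

\subsection{Closed chains and periodic configurations}
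Take $u=v=n$. Let $X_i$, $i\in\mathbb Z/M\mathbb Z$, be independent $n\times n$ Gaussian matrices. We view $X_i$ as an edge oriented from a vertex of height $i-1$ to a vertex of height $i$. The heights around a face read either $(i-1,i,i-1,i)$ or $(i-1,i,i+1,i)$. Wick's formula therefore gives
\[
\exp\big(MF^{(M)}\big)=\EE\,\exp\Big(\sum_i\frac g2\Tr(X_iX_i^\dagger)^2+\sum_i g\Tr\big(X_iX_{i+1}X_{i+1}^\dagger X_i^\dagger\big)\Big)\ .
\]
The factor $M$ on the left counts the ways of assigning heights modulo $M$ to an $M$-periodic configuration.

Set $W_i=X_iX_i^\dagger$. By polar decomposition, $X_i^\dagger X_i=U_iW_iU_i^\dagger$, where $U_i$ is Haar distributed and independent of $W_i$. The second trace above is then $\Tr(U_iW_iU_i^\dagger W_{i+1})$. By \eqref{eq:IZ}, integrating over $U_i$ produces $\cK(W_i,W_{i+1})$, so that
\begin{equation}
\exp\big(MF^{(M)}\big)=\Tr\,\cT^M\qquad(A=B=1)\ .
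\label{eq:closed}
\end{equation}

\subsection{Open chains and local extrema}
A \emph{labeled map} is a map whose vertices carry integers which differ by at most $1$ along edges. We use the bijection of Miermont \cite{Mi} and Ambj\o rn and Budd \cite{AB}, in the form given in \cite[Theorem 1, Remark 1 and Sect.~2.7]{BFG}. It sends quadrangulations with a height function to labeled maps of the same genus, and respects symmetries. Faces become edges, and local minima become faces. The other vertices are kept with their labels, and the local maxima become the vertices having no neighbor with a larger label.

Let $G_1,\ldots,G_M$ be independent $n\times v$ Gaussian matrices, let $W_i=G_iG_i^\dagger$, and let $\Pi$ be a $v\times v$ orthogonal projector of rank $u$. Consider
\[
Z_M=\EE\,\exp\Big(\sum_{i=1}^M\frac g2\Tr W_i^2+\sum_{i=1}^{M-1}g\Tr\big(G_i\Pi G_i^\dagger W_{i+1}\big)\Big)\ .
\]
We read each trace as an edge of a labeled map. In Wick's expansion, the loops of row indices are the faces and have weight $n$. The loops of column indices are the vertices. Such a loop has weight $u$ if it meets $\Pi$, i.e.\ if the vertex has a larger neighbor, and weight $v$ otherwise.

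Thus $\log Z_M$ enumerates labeled maps with labels in $\{1,\ldots,M\}$, and $\log(Z_{M+1}/Z_M)$ enumerates those with positive labels and largest label $M+1$. Now average each $G_i$ over unitary rotations on both sides. By \eqref{eq:IZ} and $s_\mu(I_u)/s_\mu(I_v)=[u]_\mu/[v]_\mu$, each coupling becomes $\cK(W_i,W_{i+1})$. Since $\cK(0,W')=1$, we arrive at
\begin{equation}
F^{(\infty)}(n,u,v)=\lim_{M\to\infty}\log\frac{Z_{M+1}}{Z_M}\ ,\qquad Z_M=(\cT^M1)(0)\ .
\label{eq:open}
\end{equation}

\section{Getting the eigenvalues from a conserved quantity}
\label{sec:conserved}

\subsection{A conserved operator}
The planar slice generating functions $P_i$ and $Q_i$ of \cite{FG} satisfy $Q_i=t_\circ+Q_i(P_{i-1}+Q_i)+P_iQ_{i+1}$. It is shown there that $J_1=Q_i-Q_{i+1}P_iP_{i-1}/t_\bullet$ does not depend on $i$. Eliminating $P_iQ_{i+1}$ gives
\[
-t_\bullet J_1=Q_iP_{i-1}(1-Q_i-P_{i-1})-t_\circ P_{i-1}-t_\bullet Q_i\ .
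\]
Our operator has the same form. To compare the two, we replace $Q_i$ by $gx$ and $P_{i-1}$ by $\partial=\partial_x$, with derivatives placed on the right. We also set $t_\bullet=gA$ and $t_\circ=gB$. After division by $g$, the expression coincides with the operator
\[
H=x\partial-(x\partial^2+B\partial)-g\,(x^2\partial+Ax)\ ,
\]
which is tridiagonal:
\begin{equation}
H\,x^k=k\,x^k-k(k+B-1)\,x^{k-1}-g\,(k+A)\,x^{k+1}\ .
\label{eq:H}
\end{equation}
Let us show that $H$ is also conserved, in the sense that it commutes with $T$. We now treat $A$ and $B$ as indeterminates.

Define two symmetric bilinear forms by $\langle x^j,x^k\rangle=m_{j+k}$ and $(x^j,x^k)=\mathbf 1_{j=k}/\delta_k$. For a polynomial $f$, Eq.~\eqref{eq:T} reads $\langle f,f_1\rangle=(f,Tf_1)$. Set $D=x\partial$. An integration by parts shows that the adjoint of $D$ for $\langle\cdot,\cdot\rangle$ is
\[
D^*=-D-B+x-gx^2\ .
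\]
Since $H=D^*\partial-gAx$, we have $\langle f,Hf_1\rangle=\langle x\,\partial f,\partial f_1\rangle-gA\langle f,xf_1\rangle$. Hence $H$ is symmetric for $\langle\cdot,\cdot\rangle$. It is also symmetric for $(\cdot,\cdot)$, by \eqref{eq:H} and the relation $\delta_{k+1}/\delta_k=g(k+A)/((k+1)(k+B))$. Therefore
\[
(f,THf_1)=\langle f,Hf_1\rangle=\langle Hf,f_1\rangle=(Hf,Tf_1)=(f,HTf_1)\ .
\]
The same computation applies to $D$, which is symmetric for $(\cdot,\cdot)$. We conclude that
\begin{equation}
HT=TH\ ,\qquad DT=TD^*\ .
\label{eq:comm}
\end{equation}

\subsection{The two spectra}
At $g=0$, the operator $H$ has the simple eigenvalues $k=0,1,2,\ldots$, and its eigenvectors are the monic Laguerre polynomials. Solving order by order in $g$ gives eigenvectors $\psi_k$ of $H$, which we normalize by $[x^k]\psi_k=1$. The coefficient of $g^j$ in $\psi_k$ has degree at most $k+j$ in $x$, and the $\psi_k$ form a basis modulo any power of $g$.

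The product of the two entries of $H$ linking $x^{j-1}$ and $x^j$ is $g\beta_j$. Eliminating from the eigenvalue equation all the components of $\psi_k$ but the $k$-th, we obtain \eqref{eq:cf} with $\nu=k$. The eigenvalue of $\psi_k$ is thus $E(k;A,B)$.

By \eqref{eq:comm}, we have $T\psi_k=\lambda_k\psi_k$ for some $\lambda_k$. The $k$-th monic Laguerre polynomial has squared norm $k!\,(B)_k$. Extracting the coefficient of $x^k$ therefore gives
\begin{equation}
\lambda_k=\delta_k\,\langle x^k,\psi_k\rangle=g^k(A)_k\,(1+O(g))\ .
\label{eq:lead}
\end{equation}
For an operator $O$, write $[O]$ for its $k$-th diagonal entry in the basis $(\psi_j)$. We have $g\,\partial_gT=DT+\frac g2\,Tx^2$ and $\partial_AH=-gx$. First order perturbation of the eigenvalues then yields
\[
g\,\partial_g\log\lambda_k=[D]+\frac g2\,[x^2]\ ,\qquad \partial_AE=-g\,[x]\ .
\]
The second relation in \eqref{eq:comm} implies $[D]=[D^*]$, that is, $2[D]+g[x^2]=[x]-B$. Hence $2g^2\partial_g\log\lambda_k=-\partial_AE-gB$. Comparing with \eqref{eq:ell} and \eqref{eq:lead}, we find
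\begin{equation}
\lambda_k=g^k\,(A)_k\;e^{\ell(k;A,B)}\ .
\label{eq:lambda}
\end{equation}

We can now prove the formulas of Sect.~\ref{sec:ens}. The $k$-th row of $T$ is $O(g^k)$, so traces are finite sums at each order and may be computed in the basis $(\psi_k)$. Formula \eqref{eq:exact} then follows from \eqref{eq:wedge}, \eqref{eq:closed} and \eqref{eq:lambda}.

Next, $\cT$ has the eigenvalue $\exp\sum_{k<n}\ell(k;A,B)$, with an eigenvector equal to $1+O(g)$. All its other eigenvalues are $O(g)$. So \eqref{eq:open} gives \eqref{eq:exactheight} for integers $n\leq u\leq v$, and hence for all $u$ and $v$ by polynomiality.

\section{Extracting the contribution of each genus}
\label{sec:genus}
From now on, $A=B=1$.

\subsection{Expansion of the continued fraction}
Set $\xi=gx$. For functions of $\xi$, a prime will denote $\xi\partial_\xi$. Introduce the potential
\[
V=\tfrac14\,\xi^2(1-\xi)^2-r\,\xi\ .
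\]
Its WKB series $S=\sum_jg^{2j}S_j$, with $S_j\in\QQ((\xi))[[r]]$, is defined by
\begin{equation}
S^2=V+g^2\Big(\frac{S''}{2S}-\frac{3S'^2}{4S^2}\Big)\ ,\qquad
S_0=-\frac{\xi(1-\xi)}2\sqrt{1-\frac{4r}{\xi(1-\xi)^2}}\ .
\label{eq:S}
\end{equation}
We set $\Omega_j(r)=\Res_{\xi=0}S_j\,d\xi/\xi$, the residue being taken order by order in $r$. Expanding the square root gives
\begin{equation}
\Omega_0(r)=\sum_{k\geq0}\frac{(3k)!}{k!^3}\,\frac{r^{k+1}}{k+1}\ ,\qquad r(1-27r)\,\Omega_0''=6\,\Omega_0\ .
\label{eq:Omega}
\end{equation}
We write $\omega=\Omega_0'={}_2F_1(\frac13,\frac23;1;27r)$. Define $\cR(t,g)=\sum_ig^{2i}R_i(t)$ by inversion:
\begin{equation}
\sum_{j\geq0}g^{2j}\,\Omega_j(\cR)=t\ .
\label{eq:inv}
\end{equation}
Its first term $R=R_0=t-3t^2-12t^3-\cdots$ is the series which appears in \cite{BEP}. We claim that
\begin{equation}
g\,\big(E(\nu;1,1)+\tfrac12\big)=\cR\big(g(\nu+\tfrac12),g\big)\ .
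\label{eq:BS}
\end{equation}

It is enough to prove this when $\nu=k$ is a non-negative integer. By the degree bound of Sect.~\ref{sec:conserved}, the series $\psi=g^k\psi_k(\xi/g)$ lies in $\QQ[[\xi]][[g]]$. At $g=0$ it equals $\xi^k(1+O(\xi))$. The eigenvalue equation becomes
\[
g\psi''-\xi(1-\xi)\psi'+(\xi^2+E\xi)\psi=0\ .
\]
Thus $Y=g\psi'/\psi-\xi(1-\xi)/2$ satisfies $Y^2+gY'=V$ with $r=g(E+\frac12)$. This Riccati equation has a unique solution in $\QQ((\xi))[[g]]$ with leading term $-\xi(1-\xi)/2$. By \eqref{eq:S}, it is $Y=S-gS'/(2S)$. Taking the residue of $Y\,d\xi/\xi$ in both expressions gives $gk=\sum_jg^{2j}\Omega_j(r)-g/2$, which is \eqref{eq:BS}.

We now turn to $\ell$. By \eqref{eq:cf}, $E-\nu$ is a symmetric function of $\nu$, $\nu+A-1$ and $\nu+B-1$. At $A=B=1$, this implies $3\,\partial_AE=\partial_\nu E-1$. View $\ell$ as a function of $g$ and $t=g(\nu+\frac12)$. Then \eqref{eq:ell} reads
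\[
6g\,(t\partial_t+g\partial_g)\,\ell=1-\partial_t\cR-6t\ .
\]
It follows that $K=g\,\partial_t\ell=\sum_ig^{2i}K_i(t)$ is a power series in $t$ and $g^2$. Let us set
\[
\mathsf B=\frac{g\partial_t/2}{\sinh(g\partial_t/2)}=1-\frac{g^2\partial_t^2}{24}+\cdots\ ,\qquad
L=K+\mathsf B\log t=\sum_{i\geq0}g^{2i}L_i(t)\ .
\]
For $i\geq1$, the difference $L_i-K_i$ is a multiple of $t^{-2i}$. Differentiating the equation for $\ell$, we therefore get
\begin{equation}
6\,(tL_i'+2iL_i)=-R_i''\qquad(i\geq0)\ .
\label{eq:L}
\end{equation}

Finally, set $q=e^{L_0}=t+12t^2+177t^3+\cdots$. By \eqref{eq:Omega} and \eqref{eq:L}, we have $dL_0/dR=1/(R(1-27R)\,\omega(R)^2)$. The functions $\omega(r)$ and $\omega(\frac1{27}-r)$ solve the same hypergeometric equation. Their Wronskian is proportional to $1/(r(1-27r))$. Moreover, the classical connection formula states that
\begin{equation}
\omega(\tfrac1{27}-r)=\sigma\,\omega(r)\log\frac1r+r\,\varphi(r)\ ,\qquad\sigma=\frac{\sqrt3}{2\pi}\ ,
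\label{eq:conn}
\end{equation}
with $\varphi$ holomorphic at $0$. Comparing derivatives and behaviors at $R=0$, we find
\begin{equation}
q=e^{-h}\ ,\qquad h=\frac{\omega(\frac1{27}-R)}{\sigma\,\omega(R)}\ .
\label{eq:q}
\end{equation}

\subsection{A sum over partitions}
We return to $t=gn$. At $u=v=n$, formula \eqref{eq:exactheight} reads $2\sinh(g\partial_t/2)F^{(\infty)}=\ell$. Hence
\begin{equation}
\sum_{\gamma\geq0}g^{2\gamma}\,\partial_t^2F^{(\infty)}_\gamma=\mathsf B\,K\ .
\label{eq:ground}
\end{equation}

In \eqref{eq:exact}, we index the $n$-element sets of integers by partitions. This gives
\[
F^{(M)}-F^{(\infty)}=\frac1M\log\sum_\mu\Lambda_\mu^M\ ,\qquad
\Lambda_\mu=\prod_{(i,j)\in\mu}\frac{\lambda_{n+j-i}}{\lambda_{n+j-i-1}}\ .
\]
The ratio $\lambda_k/\lambda_{k-1}=gk\,e^{\ell(k)-\ell(k-1)}$ has coefficients polynomial in $k$ and vanishes at $k=0$. We may therefore sum over all partitions and treat $n$ as an indeterminate.

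By the definition of $L$, the logarithm of this ratio is the mean of $L$ over the interval $[gk-\frac g2,gk+\frac g2]$. A Taylor expansion at $t=gn$ then gives $\Lambda_\mu=q^{|\mu|}e^{U(\mu)}$, where
\begin{equation}
\begin{split}
U(\mu)&=\sum_{\substack{i,j\geq0\\(i,j)\neq(0,0)}}g^{2i+j}\,L_i^{(j)}(t)\,\frac{p_{j+1}(\mu)}{(j+1)!}\ ,\\
p_j(\mu)&=\sum_{i\geq1}\Big((\mu_i-i+\tfrac12)^j-(\tfrac12-i)^j\Big)\ .
\end{split}
\label{eq:U}
\end{equation}
Write $\langle f\rangle_q=\sum_\mu f(\mu)q^{|\mu|}/\sum_\mu q^{|\mu|}$. We obtain
\begin{equation}
F^{(M)}-F^{(\infty)}=-\frac1M\sum_{k\geq1}\log(1-q^{Mk})+\frac1M\log\big\langle e^{MU}\big\rangle_{q^M}\ .
\label{eq:excited}
\end{equation}
Each order in $g$ involves finitely many averages of products of the $p_j$, and these converge for $|q|<1$. The first term on the right is the contribution of genus $1$, and the second collects the genera $\gamma\geq2$.

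\subsection{The sphere and the torus}
In genus $0$, all the ensembles coincide and \eqref{eq:ground} gives $F_0''=\log(q/t)$. This yields the numbers $4,35,\ldots$ found in \cite{BEP}.

In genus $1$, we note that $S_1$ equals $V''/(48\,S_0V)$ up to a total derivative. Its residue is
\begin{equation}
\Omega_1(r)=\sum_{k\geq0}\frac{(3k+1)(k+2)}{8(k+1)}\,\frac{(3k)!}{k!^3}\,r^k=\frac\omega2+\frac{36r-1}{24}\,\omega'\ .
\label{eq:Omega1}
\end{equation}
We have $R_1=-\Omega_1(R)/\omega(R)$. Set $\Phi=-\frac1{72}\log(R^3(1-27R))$. Then \eqref{eq:Omega} gives $6t\,\Phi'=-R_1-\frac12$, so $\Phi''$ solves \eqref{eq:L} for $i=1$. It has the same polar part $1/(24t^2)$ as $L_1$, hence $L_1=\Phi''$.

We integrate \eqref{eq:ground} twice, using $F_1^{(\infty)}=O(t^2)$, and add the first term of \eqref{eq:excited}. The result is
\begin{equation}
F^{(M)}_1=-\frac1{72}\log\frac{(1-27R)\,R^3q^3}{t^6}-\frac1M\sum_{k\geq1}\log(1-q^{Mk})\ .
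\label{eq:torus}
\end{equation}
For the ice model, this gives $c_1^{(1)}(N)=2,\,55,\,1326$ for $N=1,2,3$.

The second value is easily checked. There are $15$ toroidal $4$-valent maps with two vertices and a marked half-edge. Five of them have four parallel edges, hence $6$ Eulerian orientations. The other ten have two loops, hence $8$ orientations. Half of these $110$ orientations agree with the marked half-edge.

\section{Recovering \eqref{eq:main} by singularity analysis}
\label{sec:sing}

\subsection{Analytic continuation}
Letting $r\to\frac1{27}$ in \eqref{eq:Omega} and using \eqref{eq:conn}, we find
\[
\rho\equiv\Omega_0(\tfrac1{27})=\frac\sigma6=\frac1{4\sqrt3\,\pi}\ .
\]
Let $\cD$ be the complement in $\mathbb C$ of the closed sector $|\arg(t-\rho)|\leq\pi/3$. We show that every $F_\gamma^{(M)}$ is analytic in $\cD$. Our tool is Euler's representation
\[
\omega(r)=\sigma\int_0^1x^{-1/3}(1-x)^{-2/3}(1-27rx)^{-1/3}\,dx\ ,
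\]
valid in the slit plane $\mathbb C\setminus[\frac1{27},\infty)$.

For $\operatorname{Im}r>0$, the numbers $\theta_0=\arg r$ and $\theta_1=-\arg(\frac1{27}-r)$ are two angles of a triangle, so $\theta_0+\theta_1<\pi$. The integral shows that
\begin{equation}
0<\arg\omega(r)<\theta_1/3\ ,\qquad-\theta_0/3<\arg\omega(\tfrac1{27}-r)<0\ .
\label{eq:args}
\end{equation}
In particular $\operatorname{Re}\Omega_0'>0$, so $\Omega_0$ is injective on the upper half-plane. It also maps this half-plane into itself, since $\Omega_0(r)=r\int_0^1\omega(xr)\,dx$. By conjugation, and by monotonicity on the real half-line, $\Omega_0$ is injective on the slit plane.

The function $\Omega_0$ tends to infinity with $r$, like $(-r)^{2/3}$. By \eqref{eq:args}, its boundary values on the slit lie in the closed sector above. Its image therefore contains $\cD$. Thus $R$ is analytic in $\cD$, takes its values in the slit plane, and tends to $\frac1{27}$ as $t\to\rho$. Moreover, \eqref{eq:q} and \eqref{eq:args} give $h\neq0$ and $|\arg h|\leq\pi/3$. Hence $|q|<1$ in $\cD$.

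We prove in Appendix A that each $\Omega_j$ is analytic in the slit plane. We also prove there that, as $\Delta=\frac1{27}-r\to0$,
\begin{equation}
\Omega_j(r)\sim\sigma\,\frac{b_j}{12^j}\,(2j-2)!\;\Delta^{1-2j}\qquad(j\geq1)\ ,
\label{eq:Omegaj}
\end{equation}
and that this estimate may be differentiated. Since $\omega$ does not vanish, the $R_i$ are analytic in $\cD$. By \eqref{eq:L}, so are the $K_i$. Formulas \eqref{eq:ground} and \eqref{eq:excited} now show that $F_\gamma^{(M)}$ is analytic in $\cD$, except for a possible pole at $t=0$. There is no such pole, because $F_\gamma^{(M)}$ is a power series.

\subsection{Behavior at the singularity}
Set $\tau=\rho-t$ and $w=\sigma\log(1/\tau)$. The estimates below hold as $\tau\to0$, uniformly in closed subsectors of $\cD$. By Cauchy's formula, an equivalent of the form $C\tau^{-a}w^b$ with $a>0$ may be differentiated.

From \eqref{eq:conn} and \eqref{eq:q}, with $\Delta=\frac1{27}-R$, we get
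\[
\omega(R)\sim w\ ,\qquad\Delta\sim\frac\tau w\ ,\qquad h\sim\frac1{\sigma w}\ ,\qquad
R''=-\frac{\omega'(R)}{\omega(R)^3}\sim-\frac{\sigma}{\tau w^2}\ .
\]

Let us show by induction that $R_i\sim-\Omega_i(R)/w$ for $i\geq1$. At order $g^{2i}$, Eq.~\eqref{eq:inv} expresses $\omega R_i+\Omega_i$ as a combination of products $\Omega_j^{(k)}R_{i_1}\cdots R_{i_k}$. In these products $k\geq1$, $(j,k)\neq(0,1)$, the indices $i_a$ are positive and $j+i_1+\cdots+i_k=i$. We have $\Omega_j^{(k)}=O(\Delta^{1-2j-k})$. By the induction hypothesis, each product is then $O(\Delta^{1-2i}/w)$, which is negligible compared with $\Omega_i$. This proves the claim.

With \eqref{eq:Omegaj}, we deduce that for all $i\geq0$,
\[
R_i''\sim-\sigma\,\frac{b_i}{12^i}\,(2i)!\;w^{2i-2}\,\tau^{-2i-1}\ .
\]
Now \eqref{eq:L} reads $(t^{2i}L_i)'=-t^{2i-1}R_i''/6$, and $6\rho=\sigma$. Therefore
\begin{equation}
L_i^{(j)}\sim\frac{b_i}{12^i}\,(2i+j-1)!\;w^{2i-2}\,\tau^{-2i-j}\qquad\hbox{for }(i,j)\neq(0,0)\ .
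\label{eq:Lasym}
\end{equation}

We are ready to prove that, for all $\gamma\geq0$,
\begin{equation}
\partial_t^3F^{(M)}_\gamma\sim\frac{\kappa^{(M)}_\gamma}{12^\gamma}\,(2\gamma)!\;w^{2\gamma-2}\,\tau^{-2\gamma-1}\ .
\label{eq:Fasym}
\end{equation}

Take first $M=\infty$. By \eqref{eq:ground}, the left hand side is a combination of the $L_i^{(2\gamma-2i+1)}$ with $i\leq\gamma$, up to a term regular at $\rho$. The term $i=\gamma$ has coefficient $1$ and carries the highest power of $w$. This gives \eqref{eq:Fasym}, and settles the case $\gamma=0$ for every $M$.

For finite $M$, we need the averages in \eqref{eq:excited} as $q\to1$. Set $e_{2k}=\pi^{2k}b_k$ and $e_{2k+1}=0$. We show in Appendix B that
\begin{equation}
\Big\langle\prod_{a=1}^m\frac{h^{j_a+1}\,p_{j_a}}{j_a!}\Big\rangle_{e^{-h}}\longrightarrow\ \prod_{a=1}^me_{j_a+1}
\qquad\hbox{as }h\to0,\ |\arg h|\leq\frac\pi3\ .
\label{eq:LLN}
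\end{equation}

In genus $1$, the $t$-derivative of the first term of \eqref{eq:excited} is
\[
\langle p_1\rangle_{q^M}\,L_0'\sim\frac{\pi^2\sigma^2}{6M^2\,\tau}=\frac1{8M^2\,\tau}\ .
\]
Since $\kappa_1^{(M)}-b_1=3/(2M^2)$, this gives \eqref{eq:Fasym} for $\gamma=1$.

For $\gamma\geq2$, substitute $g=z\tau/w$ in \eqref{eq:U}, where $z$ is a formal variable. By \eqref{eq:Lasym} and $1/w\sim\sigma h$, we have
\[
U=\sum_{(i,j)\neq(0,0)}z^{2i+j}\,(1+o(1))\,\frac{b_i\,(2i+j-1)!}{12^i}\Big(\frac\sigma M\Big)^{j+2}\ \frac{(Mh)^{j+2}\,p_{j+1}}{(j+1)!}\ .
\]
The terms $o(1)$ do not depend on the partition. The limits in \eqref{eq:LLN} factorize. Hence each coefficient of $\frac1M\log\langle e^{MU}\rangle_{q^M}$ converges to the same coefficient of $U$, with the last fraction replaced by $e_{j+2}$. We take the coefficient of $z^{2\gamma-2}$, set $j=2k-2$, and use $(\pi\sigma)^2=9/12$. This gives
\[
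F^{(M)}_\gamma-F^{(\infty)}_\gamma\sim\frac{(2\gamma-3)!}{12^\gamma}\,\Big(\frac w\tau\Big)^{2\gamma-2}\ \sum_{k=1}^\gamma b_{\gamma-k}\,b_k\Big(\frac3M\Big)^{2k}\ .
\]
By \eqref{eq:kappa}, the last sum equals $\kappa_\gamma^{(M)}-b_\gamma$. Differentiating three times completes the proof of \eqref{eq:Fasym}.

It remains to apply the transfer theorem of Flajolet and Odlyzko \cite{FO} to \eqref{eq:Fasym}. Since $\sigma/\rho=6$, it yields
\[
[t^m]F^{(M)}_\gamma\sim\frac{\kappa^{(M)}_\gamma}{12^\gamma}\;\rho^{-m}\,m^{2\gamma-3}\,(6\log m)^{2\gamma-2}\ .
\]
Setting $m=N+2-2\gamma$ and multiplying by $2N$, we obtain \eqref{eq:main}.

\section{Conclusion}
\label{sec:concl}
A conserved operator, whose classical limit is a conserved quantity found for planar distances, solves the ice model in every genus. Height functions are described by the $n$ lowest levels of the continued fraction \eqref{eq:cf}. The $M$-periodic ensembles are described by $n$ fermions occupying the same levels at inverse temperature $M$. The two factors in \eqref{eq:kappa} have separate origins: the first comes from a pair of merging turning points, and the second from the thermal excitations.

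Our argument uses the fact that the two types of faces have the same weight, since this is what makes $H$ commute with $T$. It does not cover the six-vertex model with general weights, nor the Eulerian orientations of maps with arbitrary degrees. It would also be interesting to have a bijective explanation of the last term in \eqref{eq:torus}, which counts the toroidal configurations with a multivalued height.

\appendix
\section{A proof of the formula \eqref{eq:Omegaj}}
Fix $j\geq1$. By induction from \eqref{eq:S}, $S_j$ is a linear combination, with universal coefficients, of the terms
\begin{equation}
S_0\,V^{-j-l}\,V^{(n_1)}\cdots V^{(n_l)}\ ,\qquad n_a\geq1\ ,\quad n_1+\cdots+n_l=2j\ .
\label{eq:terms}
\end{equation}
On the circle $|\xi|=\frac13$ we have $|\xi(1-\xi)^2|\geq\frac4{27}$. For $|r|<\frac1{27}$, the expansion in $r$ therefore converges on this circle, and
\begin{equation}
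\Omega_j(r)=\frac1{2\pi}\int_{-\pi}^\pi S_j\,d\theta\ ,\qquad\xi=\tfrac13\,e^{\mathrm i\theta}\ .
\label{eq:period}
\end{equation}
This is a period of the differential $S_j\,d\xi/\xi$ on the curve $S_0^2=V$. The curve has genus one for $r\neq0,\frac1{27}$, so the period continues along any path avoiding these two values. Being holomorphic at $0$, it is analytic in the slit plane.

The differential is regular at $\xi=\infty$. It has no residue at the branch points, because it is odd in $S_0$. Up to an exact form, it is thus a combination over $\QQ(r)$ of $d\xi/S_0$ and of its derivative in $r$. These two forms are a basis of the cohomology, since $\omega'/\omega$ is not rational. Hence
\[
\Omega_j\in\QQ(r)\,\omega+\QQ(r)\,\omega'\ .
\]
By \eqref{eq:conn}, we get $\Omega_j=f_1(\Delta)+f_2(\Delta)\log\Delta$, with $f_1$ and $f_2$ meromorphic at $0$. It is therefore enough to prove \eqref{eq:Omegaj} for real $\Delta\to0^+$. The estimate then holds in all directions and may be differentiated.

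On the circle, we have $|V|\geq\frac13\big(\Delta+\frac1{18}(1-\cos\theta)\big)$ and $V'=O(\Delta+|\theta|)$, while the higher derivatives of $V$ are bounded. Each term \eqref{eq:terms} is thus $O\big((\Delta+\theta^2)^{1/2-2j}\big)$. Now set $\mathrm i\theta=x\sqrt\Delta$. As $\Delta\to0$,
\[
V/\Delta\longrightarrow\tilde V(x)=\frac13-\frac{x^2}{108}\ ,
\]
together with all derivatives in $x$. Dominated convergence in \eqref{eq:period} gives
\[
\Delta^{2j-1}\,\Omega_j\longrightarrow\frac1{2\pi\mathrm i}\int_{-\mathrm i\infty}^{\mathrm i\infty}\tilde S_j\,dx\ .
\]
Here $\tilde S$ is the WKB series of $\tilde V$, with derivatives taken in $x$.

The change of variable $x=\alpha z$, with $\alpha^2=3\sqrt3\,\mathrm i$, turns $\tilde S_j\,dx$ into the corresponding form for the Weber potential $z^2/4-\lambda$, where $\lambda=-\sqrt3\,\mathrm i$. The path joins infinity to infinity and passes between the two turning points. The integral is therefore twice the regularized integral from a turning point to infinity. This is the Voros coefficient of the Weber equation \cite{Vo,Ta}, which is known to be
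\[
\pm\frac{(2^{1-2j}-1)\,B_{2j}}{2j(2j-1)}\,\lambda^{1-2j}\ .
\]
Here the $B_{2j}$ are the Bernoulli numbers. The sign depends on the orientation and on the branch, but not on $j$.

Since $(2^{1-2j}-1)B_{2j}=(-4)^{-j}(2j)!\,b_j$, the limit equals $\pm\sigma\,b_j\,12^{-j}(2j-2)!$. Finally, \eqref{eq:Omega1} gives $\Omega_1\sim\sigma/(72\Delta)$, so the sign is $+$.

\section{A proof of the formula \eqref{eq:LLN}}
This estimate reflects the limit shape of random partitions, and finer ones are found in \cite{EO}. We include a short derivation.

By the theorem of Bloch and Okounkov \cite{BO}, $\langle p_{j_1}\cdots p_{j_m}\rangle_q$ is a polynomial in the Eisenstein series $E_2$, $E_4$ and $E_6$. All its terms have weight at most $\sum_a(j_a+1)$. By modular transformation, $h^kE_k(e^{-h})$ has a finite limit as $h\to0$ with $|\arg h|\leq\pi/3$. The left hand side of \eqref{eq:LLN} therefore has a limit, which we may compute for real $h>0$.

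In Frobenius coordinates, a partition is a pair of finite sets $\mathcal A$ and $\mathcal B$ of positive half-integers with $|\mathcal A|=|\mathcal B|$. We have $|\mu|=p_1$ and
\[
p_j=\sum_{a\in\mathcal A}a^j-\sum_{a\in\mathcal B}(-a)^j\ .
\]
Let us put each half-integer $a>0$ in each of the two sets independently, with probability $1/(e^{ha}+1)$. The average $\langle\cdot\rangle_{e^{-h}}$ is obtained by conditioning on $|\mathcal A|=|\mathcal B|$. By Jacobi's triple product identity, this event has probability
\[
\Big(\sum_{k\in\mathbb Z}e^{-hk^2/2}\Big)^{-1}\sim\sqrt{\frac h{2\pi}}\ .
\]

Before conditioning, $h^{j+1}p_j/j!$ is a sum of independent variables. Its mean tends to
\[
\frac{1-(-1)^j}{j!}\int_0^\infty\frac{x^j\,dx}{e^x+1}=e_{j+1}\ .
\]
Its $k$-th cumulant is $O(h^{k-1})$, so its central moment of order $2k$ is $O(h^k)$. After conditioning, the same moment is $O(h^{k-1/2})$, which still tends to $0$ for every $k\geq1$. Hence $h^{j+1}p_j/j!$ converges to $e_{j+1}$ in every $L^{2k}$. Formula \eqref{eq:LLN} follows by H\"older's inequality.

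\end{document}
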